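\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Mbf}{\mathbf M}
\newcommand{\del}{\partial}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Scal}{\mathcal S}
\newcommand{\mh}{\widehat m}
\newcommand{\la}{\langle}
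\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Finite volume schemes for the Einstein--Euler equations]
{Convergence of finite volume schemes for the Einstein--Euler equations with shock waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study explicit shock-capturing finite volume schemes for the Einstein--Euler equations in $3+1$ dimensions, without symmetry. Our main result is that these schemes converge, from well-prepared data, to spacetimes containing weak curved shocks that move through the grid. The numerical viscosity is of the order of the mesh size $h$, and the time step is at most $h^{1+\kappa}$, where $\kappa>0$ is arbitrary. The error is $O(h)$, uniformly for the metric and its first derivatives, and in $L^1$ for the fluid and the curvature. No bound on the numerical solution is assumed. The proof rests on a construction of discrete shock layers and on an $H^1$ estimate, uniform in $h$, for the adjoint of the linearized scheme.
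\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the computation of shock waves in self-gravitating relativistic fluids. We prove that first-order finite volume schemes, which make no use of the position of the shock, converge to discontinuous solutions of the Einstein--Euler equations. Our starting point is the theorem of Amorim, LeFloch, and Okutmustur \cite{ALO} on monotone schemes for a scalar conservation law on a given Lorentzian manifold, itself an extension of \cite{CCL}. That equation is a model for the fluids of general relativity, where finite volume schemes are the standard computational tool \cite{Font}. Here the scalar law is replaced by the relativistic Euler system, and the metric is computed together with the fluid.

The scalar theory depends on the maximum principle and on the uniqueness of measure-valued solutions, neither of which is available for systems. The convergence results in the literature on multidimensional systems mainly concern regular solutions (see \cite{CMS,Opt}) or measure-valued limits \cite{FKMT}. In one space dimension, weak discrete shocks were studied in \cite{MR,LiuXin,LiuYu,BH}. For the Einstein--Euler equations, convergence in the presence of shocks is known for Glimm-type schemes under spherical or plane symmetry \cite{GT,BLSS}. We know of no such result without symmetry.

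We follow the strategy of Strang \cite{Strang}, in the form developed for viscous limits by Goodman and Xin \cite{GX}, Gu\`es and Williams \cite{GW}, and Gu\`es, M\'etivier, Williams, and Zumbrun \cite{GMWZ}. One constructs an accurate approximate solution containing a shock layer and proves that it is linearly stable. Two difficulties arise in the second step. The multidimensional viscous theory flattens the shock and uses pseudodifferential symmetrizers, and this does not respect a grid. Moreover, gravitational waves cross the shock in both directions and may graze it, while their coupling to the fluid is discontinuous there.

We deal with the first difficulty by a local energy estimate for the spacetime gradient of the adjoint solution. It reduces to an inequality between quadratic forms, Lemma~\ref{alg}. We deal with the second by correcting the gravitational part of this gradient with an auxiliary layer. The duality argument goes back to Oleinik, and was developed by Tadmor \cite{Tadmor} and by LeFloch and Xin \cite{LX}. The monotone weight is an idea of Goodman \cite{Goodman}. Our structural condition (F3) plays the role of the convexity condition in \cite{Met90,FS}. A related $\dot H^{-1}$ energy method for weak planar Navier--Stokes shocks is due to Huang and Xu; see its use in \cite{NS}.

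The theorem has restrictions that are absent from the scalar theory. The shock is weak and is not at rest in the grid, the grid is Cartesian in the coordinates, the initial data contain the discrete layer, and the time step is slightly smaller than the usual one. The strength of the shock, however, is fixed as $h\to0$, and the shock is captured within a number of cells independent of $h$.

The paper is arranged as follows. Section~\ref{sec2} presents the equations and their linearization at a shock. The schemes and the main theorem are in Section~\ref{sec3}. We construct the discrete layers in Section~\ref{sec4}, establish their stability in Section~\ref{sec5}, and prove convergence in Section~\ref{sec6}. Section~\ref{sec7} contains examples.

\section{Preliminaries}\label{sec2}

\subsection{The Einstein--Euler equations}

Let $\Mbf=[-T_0,T]\times\TT^3$, with $T_0,T>0$ and coordinates $X=(t,x)$. Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. The equations are
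\begin{equation}\label{EE}
R_{\alpha\beta}-\tfrac12Rg_{\alpha\beta}=8\pi T_{\alpha\beta},\qquad
\nabla_\alpha T^{\alpha\beta}=0,\qquad \nabla_\alpha(\mathsf n\mathsf U^\alpha)=0,
\end{equation}
where $T^{\alpha\beta}=(\mathsf e+\mathsf p)\mathsf U^\alpha\mathsf U^\beta+\mathsf pg^{\alpha\beta}$. Here $\mathsf n>0$ is the baryon density, $\mathsf e$ the energy density, $\mathsf p=\mathsf p(\mathsf n,\mathsf e)$ the pressure, and $\mathsf U$ the unit velocity. We assume that the slices $t=\mathrm{const}$ are space-like and that $\del_t$ is time-like. We use a generalized harmonic gauge, $g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=\mathsf H^\mu(X)$, with $\mathsf H$ smooth and given.

As in \cite{FM}, the unknown $v=(g,\Pi,\Phi)$, with $\Pi=\del_tg$ and $\Phi_i=\del_ig$, then satisfies
\begin{equation}\label{FM}
\del_tg=\Pi,\qquad \del_t\Phi_i-\del_i\Pi=0,\qquad
\del_t\Pi+\del_j\Big(\frac{2g^{0j}\Pi+g^{ij}\Phi_i}{g^{00}}\Big)=G_\Pi,
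\end{equation}
where $G_\Pi$ is a smooth function of $X$, $v$, and the fluid state. We describe the fluid by $u=|\det g|^{1/2}(\mathsf n\mathsf U^0,T^0{}_\mu)\in\RR^5$. With $w=(v,u)$, the equations take the form
\begin{equation}\label{sys}
\del_tv+\del_j\big(B^j(g)v\big)=G_v(X,w),\qquad
\del_tu+\del_jf^j(g,u)=G_u(X,w),
\end{equation}
which we abbreviate as $\del_\mu\mathbf f^\mu(w)=G(X,w)$.

Set $f^0=u$, $A^\mu=\del_uf^\mu$, and $B^0=I$. For a covector $\eta$ we write $f_\eta=\eta_\mu f^\mu$, $A(\eta)=\eta_\mu A^\mu$, and so on. The matrices $B^j$ are symmetric with respect to the positive form $|\dot g|^2+|\dot\Pi|^2-(g^{ij}/g^{00})\,\dot\Phi_i\cdot\dot\Phi_j$. The matrix $B(\eta)$ is invertible if $\eta_0\neq0$ and $\eta$ is not null.

We assume that the equation of state is smooth, thermodynamically stable, and genuinely nonlinear, with sound speed in $(0,1)$. An ideal gas with adiabatic exponent in $(1,2]$ is an example. We shall use the following properties.
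\begin{itemize}
\item[(F1)] There is a smooth positive definite matrix $S(g,u)$ such that the $SA^j$ are symmetric. The eigenvalues of $\nu_jA^j$ have constant multiplicity for $\nu'=(\nu_1,\nu_2,\nu_3)\neq0$.
\item[(F2)] The smallest eigenvalue $\lambda(g,u,\nu')$ is simple. Its right and left eigenvectors can be normalized by $r\cdot\nabla_u\lambda=1$ and $l\cdot r=1$.
\item[(F3)] If $A(\eta)r=0$, then $\eta$ is a multiple of $\nu=(-\lambda,\nu')$.
\end{itemize}
The first two are classical; see \cite{RS} for the symmetrizer. To check (F3), let $\dot{\mathsf p}\neq0$ and $\dot{\mathsf U}$ be the pressure and velocity components of $r$. If $A(\eta)r=0$, the momentum equation gives
\[
(\mathsf e+\mathsf p)\,\eta(\mathsf U)\,\dot{\mathsf U}+\dot{\mathsf p}\,\eta^\perp=0,
\]
where $\eta^\perp$ is the part of $\eta$ orthogonal to $\mathsf U$. So $\eta$ is determined by the number $\eta(\mathsf U)$, and (F3) follows. Since $l$ is a positive multiple of $Sr$, the same conclusion holds if $A(\eta)^Tl=0$.

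\subsection{Shock solutions}

Fix a compact set $\Kcal$ of admissible states $(g,u)$ and a number $s_0>0$. Let $\Sigma\subset\Mbf$ be a smooth two-sided hypersurface swept out by closed surfaces $\Sigma_t\subset\TT^3$, which need not be connected. Near $\Sigma$ we use coordinates $(p,\theta)$, where $\theta$ is the signed Euclidean distance to $\Sigma_t$ and $p\in\Sigma$ is the nearest point in the same slice. Then $\nu=\nabla_X\theta$ depends only on $p$, we have $|\nu'|=1$, and $-\nu_0$ is the speed of $\Sigma_t$. Superscripts $\pm$ refer to the sides $\pm\theta>0$, and $[u]=u^+-u^-$.

\begin{definition}\label{def}
A \emph{shock solution of strength at most $\delta_0$} is a weak solution $w$ of \eqref{sys} with the following properties. It is smooth off $\Sigma$ and up to $\Sigma$ from each side, $v$ is continuous, and $(g,u)$ takes values in $\Kcal$. On $\Sigma$,
\begin{equation}\label{lax}
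\lambda(g,u^+,\nu')<-\nu_0<\lambda(g,u^-,\nu'),\qquad
|[u]|\le\delta_0,\qquad |\nu_0|\ge s_0.
\end{equation}
\end{definition}

The first condition is Lax's entropy condition. It covers both acoustic families, since the orientation of $\Sigma$ is at our disposal. The last one holds for some $s_0>0$ if, for example, $\del_t$ is inside the sound cone for all states in $\Kcal$ and $\delta_0$ is small.

We distinguish two kinds of constants. The constant $c_0>0$ and those implied by $O(\cdot)$ are \emph{structural}: they depend only on the equation of state, on $\Kcal$ and $s_0$, and on the numerical fluxes and the exponent $\kappa$ of Section~\ref{sec3}. We always take $\delta_0$ small in terms of these. The constants $C,c>0$ may also depend on the solution and on $\delta_0$, but not on the discretization parameters.

By the theory of weak Lax shocks, for each $p\in\Sigma$ there is a unique state $u_*$ on the segment $[u^-,u^+]$ such that $\lambda(g,u_*,\nu')=-\nu_0$. It is smooth in $p$. From now on $r$ and $l$ are evaluated at $(g,u_*,\nu')$, and
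\begin{equation}\label{weak}
u^\pm=u_*\mp\delta r+O(\delta^2),\qquad \delta:=-\tfrac12\,l\cdot[u]>0.
\end{equation}
Since sound is slower than light, $B(\nu)^{-1}=O(1)$.

\subsection{The linearized problem}

Fix $p\in\Sigma$ and a covector $\zeta=\zeta_1-i\gamma\,dt$, with $\zeta_1$ real and $\gamma>0$. Consider the solutions of the frozen linearized Euler equations that have tangential frequency $\zeta$ and decay away from $\Sigma$. By \eqref{lax}, they vanish on the negative side, and their traces on the positive side form a space $E(\zeta)$ of dimension four. Majda's uniform stability condition is
\begin{equation}\label{lop}
\big|A^+(\nu)\dot u+i\psi[f_\zeta]\big|\ge c\,\big(|\dot u|+|\zeta|\,|\psi|\big),
\qquad \dot u\in E(\zeta),\quad\psi\in\mathbb C,
\end{equation}
where $|\zeta|$ is the norm of the restriction of $\zeta$ to $T_p\Sigma$. The next fact is due to M\'etivier \cite{Met90}. We include a proof under our hypotheses.

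\begin{lemma}
Condition \eqref{lop} holds uniformly in $p$ and $\zeta$.
\end{lemma}

\begin{proof}
Exactly one root $\xi$ of $\det A^+(\zeta+\xi\nu)=0$ has $\operatorname{Im}\xi<0$. Put $\eta=\zeta+\xi\nu$, and let $\ell\ne0$ be a row vector with $\ell A^+(\eta)=0$. Then $\ell A^+(\nu)$ annihilates $E(\zeta)$, and $[f_\zeta]=[f_\eta]$ by the jump relation. So it suffices to bound $|\ell[f_\eta]|$ from below.

Taking the imaginary part of $\ell A^+(\eta)(S^+)^{-1}\ell^*=0$, we find $\ell A^+(\nu)(S^+)^{-1}\ell^*<0$. At $u_*$ the matrix $A(\nu)S^{-1}$ is nonnegative, with kernel spanned by $l$. Hence we may normalize $\ell=l^T+O(\delta^{1/2})$. It follows that $A(\eta)^Tl=O(\delta^{1/2}|\eta|)$, and (F3) gives $\eta=\xi'\nu+O(\delta^{1/2}|\eta|)$ for some $\xi'\in\mathbb C$. Expand $f_\eta$ at $u^+$, and use \eqref{weak} and $l\cdot\del_u^2f_\nu(r,r)=1$. We obtain
\[
\ell[f_\eta]=-\tfrac12\,\ell\,\del_u^2f_\eta([u],[u])+O(\delta^3|\eta|)
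=-2\delta^2\big(\xi'+O(\delta^{1/2}|\eta|)\big).
\]
The modulus of this number is at least $c_0\delta^2|\eta|$.
\end{proof}

Let $\|Y\|_{k,\gamma}=\sum_{|\alpha|\le k}\gamma^{k-|\alpha|}\|e^{-\gamma t}\del^\alpha Y\|_{L^2(\Mbf\setminus\Sigma)}$, and let $|\cdot|_{k,\gamma}$ be the analogous norm on $\Sigma$. We say that a function \emph{vanishes in the past} if it vanishes near $t=-T_0$. We quote the linear theory of shock fronts from \cite{Majda}; see also \cite{Met01} and \cite[Chapter 12]{BS}. The block structure condition required there follows from (F1) by \cite{Met00}.

\begin{theorem}\label{majda}
Assume \textup{(F1)} and \eqref{lop}, and consider the problem
\[
A^\mu\del_\mu\dot u+C_1\dot u=Y\ \text{ off }\Sigma,\qquad
[A(\nu)\dot u]+[f^\mu]\del_\mu\psi+C_2\psi=y\ \text{ on }\Sigma,
\]
with coefficients smooth up to $\Sigma$. For data $Y,y$ of class $H^k$ that vanish in the past, there is a unique solution vanishing in the past. For large $\gamma$ it satisfies
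\[
\gamma\|\dot u\|_{k,\gamma}+\gamma^{1/2}|\psi|_{k+1,\gamma}
\le C\big(\|Y\|_{k,\gamma}+\gamma^{1/2}|y|_{k,\gamma}\big).
\]
\end{theorem}

Extend $w^\pm$ smoothly across $\Sigma$, and set $\mathbf c=\del_\theta\big(\mathbf f_\nu(w^+)-\mathbf f_\nu(w^-)\big)$ on $\Sigma$.

\begin{proposition}\label{outer}
Let $Y$ be piecewise smooth and $y$ smooth, both vanishing in the past. Then the problem
\begin{equation}\label{linp}
\begin{aligned}
\del_\mu\big(D\mathbf f^\mu(w)\dot w\big)-D_wG\,\dot w&=Y&&\text{off }\Sigma,\\
[D\mathbf f_\nu(w)\dot w]+[\mathbf f^\mu]\del_\mu\psi-\mathbf c\psi&=y&&\text{on }\Sigma
\end{aligned}
\end{equation}
has a solution vanishing in the past, with $\dot w$ piecewise smooth and $\psi$ smooth.
\end{proposition}

\begin{proof}
The continuity of $v$ and the first two equations in \eqref{FM} show that the $g$ and $\Phi$ components of $\mathbf c$ vanish. The corresponding components of \eqref{linp} thus say that the distributions $\del_t\dot g-\dot\Pi$ and $\del_t\dot\Phi_i-\del_i\dot\Pi$ are determined by the data. So is $\del_i\dot g-\dot\Phi_i$, by integration in time. Off $\Sigma$ it is piecewise smooth, because $\del_t$ is transversal to $\Sigma$. We may therefore replace $\del_i\dot g$ by $\dot\Phi_i$ plus a known function in the remaining equations, and the new problem is equivalent to \eqref{linp}.

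Given $(\dot u,\psi)$, the unknown $\dot v$ now solves a symmetric hyperbolic system with principal part $B^\mu\del_\mu$. The surface $\Sigma$ is noncharacteristic, and $[\dot v]$ is a prescribed affine function of $\psi$. After subtracting an extension of this jump, we have a Cauchy problem. Apply the energy estimate to tangential derivatives and recover the normal ones from the equation. Up to terms depending only on the data, we get
\[
\gamma\|\dot v\|_{k,\gamma}\le C\big(\|\dot u\|_{k,\gamma}+|\psi|_{k+1,\gamma}\big),
\qquad \gamma^{1/2}|\dot g^\pm|_{k,\gamma}\le C\|\dot v\|_{k,\gamma}.
\]
The second bound comes from integrating the equation for $\dot g$ in time.

Given $\dot v$, the pair $(\dot u,\psi)$ solves the problem of Theorem~\ref{majda}. Its interior data involve $\dot v$ and its boundary data involve $\dot g^\pm$, both undifferentiated. The composition of the two solution maps is therefore a contraction for large $\gamma$. By uniqueness, the fixed point does not depend on $k$.
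\end{proof}

\section{Notation and main results}\label{sec3}

\subsection{Finite volume schemes}

Let $1/h$ be an integer, $\tau>0$, and $t_n=n\tau$. The cells are $[t_n,t_{n+1})\times(x+[-h/2,h/2)^3)$, with $x\in h\mathbb Z^3/\mathbb Z^3$. We denote by $D_j^+$, $D_j^-$, and $D_j^0$ the forward, backward, and centered difference quotients. We also set $\Delta_h=\sum_jD_j^+D_j^-$ and $D_0^+w^n=(w^{n+1}-w^n)/\tau$. Integrating \eqref{sys} over a cell and replacing the lateral fluxes by numerical ones gives the scheme
\begin{equation}\label{scheme}
\Scal_h(w):=D_0^+w+\sum_jD_j^-\,\mathbf F^j\big(w,w(\cdot+he_j)\big)-G(X,w)=0.
\end{equation}

\subsection{Assumptions on the numerical flux-functions}

For the metric we use the Lax--Friedrichs flux
\[
\tfrac12\big(B^j(g)v+B^j(g')v'\big)-\tfrac q2(v'-v),
\]
with any constant $q>0$. For the fluid we allow any flux $F^j(g,u;g',u')$ that is smooth near the diagonal and has the following two properties.
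\begin{itemize}
\item \emph{Consistency:} $F^j(g,u;g,u)=f^j(g,u)$.
\item \emph{Dissipation:} if $Q^j=\del_uF^j-\del_{u'}F^j$ on the diagonal, then the symmetric part of $SQ^j$ is positive definite.
\end{itemize}
The second property replaces the monotonicity of the scalar theory. Finally, we fix $\kappa\in(0,1]$ and require
\begin{equation}\label{step}
0<\sigma:=\tau/h\le h^\kappa.
\end{equation}

\subsection{Main result of convergence}

\begin{theorem}[Convergence to shock solutions of the Einstein--Euler equations]\label{main}
There is a structural constant $\delta_0>0$ with the following property. Let $w=(v,u)$ be a shock solution of strength at most $\delta_0$. For all small $h$, and all $\tau$ satisfying \eqref{step}, there is a grid function $\bar w^0$ such that, whenever
\[
\max_x|w^0_x-\bar w^0_x|\le h^5,
\]
the solution of \eqref{scheme} with data $w^0$ is defined for $0\le t_n\le T$. At the grid points $X=(t_n,x)\notin\Sigma$ it satisfies
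\begin{equation}\label{error}
\begin{aligned}
|v^n_x-v(X)|&\le Ch,\\
|u^n_x-u(X)|+\sum_\mu|D_\mu^+v^n_x-\del_\mu v(X)|&\le C\big(h+e^{-c\dist(X,\Sigma)/h}\big),
\end{aligned}
\end{equation}
the time difference being omitted at the last step.
\end{theorem}

Suppose that $w$ comes from a solution of \eqref{EE}. Then the computed metric and connection converge uniformly at the rate $h$. The fluid variables, and the curvature computed from $v^n$ and its difference quotients, stay bounded and converge in $L^1(\TT^3)$ at the rate $h$, uniformly in time. In particular, the Einstein constraints are satisfied up to $Ch$ in $L^1$.

\begin{remark}
The data $\bar w^0$ are obtained by replacing the jump with a discrete shock profile and adding correctors. They satisfy \eqref{error} and depend only on the solution for $t\le0$. The threshold $\delta_0$ does not depend on $T$, on the shape of $\Sigma$, or on the size of the derivatives of $g$ and $u$.
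\end{remark}

\section{Discrete shock layers}\label{sec4}

\subsection{The profile equation}

Fix $p\in\Sigma$ and freeze $g=g(p)$. In the limit $\sigma\to0$, a fluid layer $U(\theta/h)$ must satisfy
\begin{equation}\label{prof}
\Fcal(U)(z):=\nu_0U(z)+\sum_j\int_{z-\nu_j}^zF^j\big(U(y),U(y+\nu_j)\big)\,dy=f_\nu(u^\pm),
\end{equation}
with $U(\pm\infty)=u^\pm$. The operator $\Lcal_*=D\Fcal(u_*)$ is a convolution with symbol
\begin{equation}\label{symbol}
L(\xi)=\nu_0+\xi^{-1}\sum_j\big(A^j\sin\nu_j\xi-iQ^j(1-\cos\nu_j\xi)\big).
\end{equation}
Let $\Lcal_B$ be the operator obtained on replacing $A^j,Q^j$ by $B^j,qI$. Set
\[
b=\tfrac12\sum_j\nu_j^2\;l\cdot Q^jr\ge c_0.
\]

\begin{lemma}\label{kernel}
\textup{(i)} The operator $\Lcal_B$ and its adjoint are inverted by convolution with measures $K$ that satisfy $\int e^{c_0|z|}\,d|K|=O(1)$.

\textup{(ii)} There is a measure $K$ with the same bound such that, for bounded $\rho$ and $N$, the relations
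\begin{equation}\label{rep}
W=\rho r+K*N,\qquad b\rho'=-l\cdot N
\end{equation}
imply $\Lcal_*W=N$. Conversely, every continuous solution of $\Lcal_*W=N$ that vanishes at infinity has this form.
\end{lemma}

\begin{proof}
Suppose that $L(\xi)y=0$ with $y\ne0$ and $\xi\in\RR\setminus\{0\}$. The imaginary part of $y^*SL(\xi)y$ vanishes, so $\cos\nu_j\xi=1$ for all $j$. Then $L(\xi)=\nu_0I$, a contradiction. Moreover, $L(\xi)=\nu_0I+O(1/|\xi|)$ in any fixed horizontal strip. The same arguments apply to $\Lcal_B$, whose symbol at $\xi=0$ is the invertible matrix $B(\nu)$.

For the fluid, $L(\xi)=A(\nu)-\frac{i\xi}2\sum_j\nu_j^2Q^j+O(\xi^2)$. Hence
\[
\widehat K(\xi):=L(\xi)^{-1}+\frac{r\,l^T}{i\xi b}
\]
is holomorphic at the origin. By compactness of the set of parameters, $\widehat K$ and the inverse symbol of $\Lcal_B$ are holomorphic in a fixed strip, where they equal $\nu_0^{-1}I+O((1+|\xi|)^{-1})$. The Paley--Wiener theorem and the Cauchy--Schwarz inequality give the bounds on the kernels.

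The definition of $\widehat K$, together with $L(0)r=0$, shows that \eqref{rep} implies $\Lcal_*W=N$. Conversely, if $\Lcal_*W=N$ then $(W-K*N)'=-b^{-1}(l\cdot N)r$. If $W$ vanishes at infinity, this gives \eqref{rep}.
\end{proof}

We need to control the direction of the derivative of the profile even in its tails. This will come from the following Harnack-type inequality.

\begin{lemma}\label{harnack}
Let $V\not\equiv0$ be continuous and vanish at infinity, and suppose that $|\Lcal_*V(z)|\le O(\delta)\sup_{|y-z|\le2}|V(y)|$. Then the function $\rho$ in the representation \eqref{rep} of $V$ has no zero, and
\[
V=\rho\,\big(r+O(\delta)\big),\qquad \rho'=O(\delta)\rho.
\]
\end{lemma}

\begin{proof}
Write $V^\sharp(z)=\sup_ye^{-c_0|z-y|}|V(y)|$, and define $\rho^\sharp$ likewise. With $N=\Lcal_*V$ we have $|N|+|K*N|=O(\delta)V^\sharp$. Since $(V^\sharp)^\sharp=V^\sharp$, it follows that $V^\sharp=O(\rho^\sharp)$ and $|\rho'|=O(\delta)\rho^\sharp$.

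Suppose that the supremum defining $\rho^\sharp(z)>0$ is attained at a point $y\neq z$. Then $|\rho'(y)|=c_0|\rho(y)|$, and the triangle inequality gives $\rho^\sharp(y)=|\rho(y)|$. This is impossible for small $\delta$. Hence $\rho^\sharp=|\rho|$, and the lemma follows.
\end{proof}

\subsection{Existence of profiles}

Set $\omega=\delta/(2b)$ and $\vartheta_1=2-\kappa/2$. We call a smooth function $W(X,z)$ a \emph{layer function} if it has smooth limits $W^\pm(X)$ and, for every $\vartheta<\vartheta_1$, each derivative of $W-W^\pm$ is bounded by $Ce^{-\vartheta\omega(p)|z|}$ for $\pm z\ge0$. Here $X$ ranges over $\Sigma$ or a neighborhood of it. The function is \emph{decaying} if $W^\pm=0$. Layer functions are preserved by differentiation, smooth composition, and smooth shifts of $z$. Decaying ones are also preserved by multiplication by $z$.

\begin{proposition}\label{profile}
There is a layer function $U(p,z)=u_*+O(\delta)$ on $\Sigma\times\RR$ that solves \eqref{prof}. The function $\mathsf m=-l\cdot\del_zU$ satisfies
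\begin{equation}\label{cone}
c\,e^{-(2+\kappa/2)\omega|z|}\le\mathsf m(z)\le O(\delta^2),\qquad
\del_zU(z+y)=-\mathsf m(z)\big(r+O(\delta)\big)
\end{equation}
for $y=O(1)$. The operator $D\Fcal(U)$ maps the decaying layer functions onto themselves.
\end{proposition}

\begin{proof}
\emph{Step 1: an approximate profile.} Let $\rho_0=-\delta\tanh\omega z$, so that $b\rho_0'=-\frac12\delta^2\sech^2\omega z$, and let
\[
U^0=\tfrac12(u^++u^-)+\tfrac12[u]\tanh\omega z=u_*+\rho_0r+O(\delta^2).
\]
By Taylor expansion and the jump relation, $Y_0=\Fcal(U^0)-f_\nu(u^\pm)$ equals
\[
-\tfrac12\delta^2\sech^2(\omega z)\,\del_u^2f_\nu(r,r)
-\tfrac12\rho_0'\sum_j\nu_j^2Q^jr+O(\delta^3\sech^2\omega z).
\]
We work with continuous functions and the norm $\|W\|=\sup e^{\vartheta\omega|z|}|W|$, where $0<\vartheta\le\vartheta_1$. Then $\|Y_0\|=O(\delta^2)$ and $\|l\cdot Y_0\|=O(\delta^3)$.

\emph{Step 2: a right inverse.} Write $D\Fcal(U^0)=\Lcal_*+\Pcal$. With suprema taken over $|y-z|\le2$, we have
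\begin{equation}\label{pert}
\begin{aligned}
|\Pcal W|&=O(\delta)\sup|W|,\\
l\cdot\Pcal(\rho r)&=\rho_0\rho+O(\delta^2)\sup|\rho|+O(\delta)\sup|\rho'|.
\end{aligned}
\end{equation}
Give the data the norm $\|Y\|_*=\|Y\|+\delta^{-1/2}\|l\cdot Y\|$. For $\|Y\|_*\le1$, set
\[
\rho(z)=-\frac1b\int_0^z\frac{\cosh^2\omega y}{\cosh^2\omega z}\;l\cdot Y(y)\,dy,
\qquad N=Y-\rho_0\rho r,\qquad W=\rho r+K*N.
\]
Then $b\rho'=-l\cdot N$, so $\Lcal_*W=N$. Since $\vartheta\le\vartheta_1<2$, we have $\delta\|\rho\|+\|\rho'\|=O(\delta^{1/2})$ and $\|N\|=O(1)$. By \eqref{pert}, the defect
\[
D\Fcal(U^0)W-Y=\Pcal W-\rho_0\rho r
\]
has norm $O(\delta^{1/2})$, and its $l$ component has norm $O(\delta)$. It is thus $O(\delta^{1/2})$ in the norm $\|\cdot\|_*$. A Neumann series gives a right inverse $\mathsf R$ of $D\Fcal(U^0)$ with
\[
\|\mathsf RY\|=O(\delta^{-1/2})\|Y\|_*=O(\delta^{-1})\|Y\|.
\]

\emph{Step 3: the profile.} Take $\vartheta=\vartheta_1$. We have $\|\mathsf RY_0\|=O(\delta^{3/2})$, and the nonlinear part of $\Fcal$ is quadratic. The contraction principle therefore gives a solution $U$ of \eqref{prof} with $\|U-U^0\|=O(\delta^{3/2})$. The operator $D\Fcal(U)=D\Fcal(U^0)+O(\delta^{3/2})$ has a right inverse for each $\vartheta\in(0,\vartheta_1]$. Since $\nu_0\neq0$, equation \eqref{prof} shows that $U$ is smooth and that its derivatives decay at the rate $\vartheta_1\omega$.

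Now $D\Fcal(U)U'=0$, so Lemma~\ref{harnack} applies to $V=U'$. By \eqref{pert}, the corresponding $\rho$ satisfies $b\rho'=(\rho_0+O(\delta^{3/2}))\rho$, and hence $|\rho'|\le(2+\kappa/2)\omega|\rho|$. Since $\mathsf m=-\rho(1+O(\delta))$ and $\int\mathsf m=2\delta$, we obtain \eqref{cone}.

\emph{Step 4: dependence on $p$.} Translate $U$ so that $l\cdot(U(0)-u_*)=0$. Lemma~\ref{harnack}, applied to a difference, shows that there is only one such profile within $O(\delta)$ of $u_*$. It also shows that the kernel of $D\Fcal(U)$ is spanned by $U'$. So $W\mapsto(D\Fcal(U)W,\,l\cdot W(0))$ is an isomorphism.

Near a point $p_0$, fix the weight $e^{\vartheta\omega(p_0)|z|}$ with $\vartheta<\vartheta_1$. Work in the closed subspace where the weighted function tends to zero; translations act continuously on it. The implicit function theorem shows that $U-U^0$ is continuous in $p$, and by \eqref{prof} so are its $z$ derivatives. Differentiating \eqref{prof} in $p$ costs at most one $z$ derivative. Taking difference quotients in $p$ and using the isomorphism, we get smoothness by induction. The same argument applies to the solution of $D\Fcal(U)W=Y$, $l\cdot W(0)=0$.
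\end{proof}

\subsection{Approximate solutions}

We now apply $\Scal_h$ to functions of the continuous variable $X$. Let $\chi_0(\theta)$ be a cutoff with values in $[0,1]$, equal to $1$ near $\Sigma$ and supported where the coordinates $(p,\theta)$ are defined.

\begin{proposition}\label{approx}
For small $h$ there is a smooth function $\bar w=(\bar v,\bar u)$, defined for $-T_0/2\le t\le T$, that satisfies the bounds \eqref{error} and
\begin{equation}\label{res}
|\Scal_h(\bar w)|\le Ch^5,\qquad |\nabla\bar v|\le C.
\end{equation}
Moreover, there are a phase $z=\theta/h+\psi(p)$, with $\psi$ bounded in $C^1$, and a constant $C_*$ with the following property. Set
\[
m=h^{-1}\chi_0(\theta)\,\mathsf m(p,z),\qquad \mh=m+C_*.
\]
Then $h\mh=O(\delta_0^2)$, and for $|X'-X|\le4h$,
\begin{equation}\label{struct}
\begin{gathered}
\del_\mu\bar u(X')=-m\,\nu_\mu r+O(\delta_0\mh),\qquad
\del_\mu\bar g(X')=O(\delta_0\mh),\\
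m\,\big|(\bar g,\bar u)(X')-(g(p),u_*)\big|=O(\delta_0\mh),
\end{gathered}
\end{equation}
where $m$, $\mh$, and $p$ are evaluated at $X$.
\end{proposition}

\begin{proof}
\emph{Step 1: the expansion.} Near $\Sigma$ we look for
\[
\bar w=\sum_{j\ge0}h^jW_j(X,z),\qquad z=\theta/h+\sum_{j\ge0}h^j\psi_j(p),
\]
where the $W_j$ are layer functions. Their limits $W_j^\pm$ will be smooth extensions of a piecewise smooth function on $\Mbf$. All coefficients are formal power series in $\sigma$, of which only finitely many terms will be used.

Taylor expansion at fixed $(X,z)$ gives $h\Scal_h(\bar w)=\sum_jh^j\Rcal_j(X,z)$, with layer functions $\Rcal_j$. The first one is $\Rcal_0=\del_z\Gcal_\sigma(\nu;W_0)$, where
\[
\Gcal_\sigma(\nu;W)=\nu_0\int_0^1W(z+y\sigma\nu_0)\,dy
+\sum_j\int_{z-\nu_j}^z\mathbf F^j\big(W(y),W(y+\nu_j)\big)\,dy.
\]
Note that $\Gcal_\sigma(\nu;W)^\pm=\mathbf f_\nu(W^\pm)$. Next expand each $\Rcal_j$ at $\theta=0$ and substitute $\theta=h(z-\sum_ih^i\psi_i)$. This gives a series $\sum_jh^j\Ical_j(p,z)$. We shall arrange that
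\begin{equation}\label{goal}
\Rcal_j^\pm=0\ \text{ for }\pm\theta\ge0,\qquad \Ical_j=0.
\end{equation}
The first condition is also imposed, in the obvious way, far from $\Sigma$.

\emph{Step 2: the leading term.} On $\Sigma$, take $W_0=(v(p),U(p,z))$ when $\sigma=0$. Order the unknowns as $g$, $(\Pi,\Phi)$, $u$. Then $D_W\Gcal_0$ is block triangular, and its diagonal blocks come from $\Lcal_B$ and $D\Fcal(U)$. By Lemma~\ref{kernel} and Proposition~\ref{profile}, it maps the decaying layer functions onto themselves.

We can therefore add decaying terms $\sigma^kU_k$, $k\ge1$, to the fluid component so that $\Gcal_\sigma(\nu;W_0)$ is constant to all orders in $\sigma$. The operator $D_W\Gcal_\sigma$ is then onto as well, order by order. Let $\chi(z)$ be a smooth step from $0$ to $1$, and extend $W_0$ off $\Sigma$ by adding
\[
\chi(z)\big(w^+(X)-w^+(p)\big)+(1-\chi(z))\big(w^-(X)-w^-(p)\big).
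\]
Then $\Ical_0=0$. The first condition in \eqref{goal} holds for $j=0,1$, because $w$ solves \eqref{sys}.

\emph{Step 3: induction.} Let $j\geq 1$. Suppose that $W_i$ and $\psi_{i-1}$ have been chosen for $i<j$, that $\Ical_i=0$ for $i<j$, and that the first condition in \eqref{goal} holds up to index $j$. Then $\Ical_j$ is decaying, and
\[
\Ical_j=\del_z\big(D_W\Gcal_\sigma\,W_j+D_\nu\Gcal_\sigma\,\nabla\psi_{j-1}\big)
-\psi_{j-1}\,\del_\theta\Rcal_0+\text{known terms}.
\]
Hence $\int\Ical_j\,dz=0$ is the second equation in \eqref{linp} for $(W_j^\pm,\psi_{j-1})$, with known $y$. Likewise, $\Rcal_{j+1}^\pm=0$ is the first equation, with known $Y$.

Cut off these data at early times and apply Proposition~\ref{outer}. Each cutoff shortens the time interval, but by as little as we please. With the provisional choice $W_j=\chi W_j^++(1-\chi)W_j^-$, the function $\Ical_j$ has a decaying primitive. By Step 2, we can add a decaying function of $(p,z)$ to $W_j$ so that $\Ical_j=0$.

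\emph{Step 4: truncation.} Keep the terms with $j\le6$ and the powers $\sigma^k$ with $k\le6/\kappa$. Away from $\Sigma$, join the result to $\sum_jh^jW_j^\pm$; the error is exponentially small. By \eqref{goal}, the derivatives of $\Rcal_j(p,\theta',z)$ are bounded by $Ce^{-c|z|}$ when $\theta'$ is between $0$ and $\theta$ and $z=z(X)$. Thus $\Rcal_j$ differs from its Taylor polynomial of degree five in $\theta$ by at most $C|\theta|^6e^{-c|z|}\le Ch^6$. Since the $\Ical_j$ vanish, $|h\Scal_h(\bar w)|\le Ch^6$. The other bounds in \eqref{error} and \eqref{res} follow from the form of $W_0$.

\emph{Step 5: the gradient.} By construction, near $\Sigma$,
\[
\big|\del_\mu\bar u-h^{-1}\nu_\mu\,\del_zU(p,z)\big|
\le C+Ch^{\kappa-1}e^{-(2-\kappa)\omega|z|}.
\]
Let $\varrho=(2-\kappa)/(2+\kappa/2)$, so that $1-\kappa<\varrho<1$. By the lower bound in \eqref{cone}, the last term is at most $Ch^{\kappa+\varrho-1}(1+m)$. This is less than $\delta_0(1+m)$ for small $h$. Also, $m|\theta|\le C$. Now \eqref{struct} and the bound on $h\mh$ follow from \eqref{cone}, if we take $C_*$ large and then $h$ small.
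\end{proof}

\section{Discrete stability estimates}\label{sec5}

For grid functions, $\int$ denotes $h^3\sum_x$, and $\la\cdot,\cdot\ra$ and $\|\cdot\|$ are the associated scalar product and norm. We set $\|\phi\|_1^2=\|\phi\|^2+\sum_j\|D_j^+\phi\|^2$, and let $\|\cdot\|_{-1}$ be the dual norm.

Let $\mathsf L$ be the linearization of $\Scal_h$ at $\bar w$, in which we omit the variation of $g$ in the coefficients $B^j(g)$ and in the fluxes $F^j$. The omitted terms will be treated in Section~\ref{sec6}. The purpose of this section is to prove the following estimate.

\begin{proposition}\label{stab}
For small $h$ and $t_n\le T$, every grid function $e$ satisfies
\[
\|e^n\|_{-1}\le C\Big(\|e^0\|_{-1}+\tau\sum_{k<n}\|(\mathsf Le)^k\|_{-1}\Big).
\]
\end{proposition}

Write $D_0\phi^n=(\phi^n-\phi^{n-1})/\tau$ and $D_j=D_j^-$. The adjoint scheme for $\phi=(\phi_v,\phi_u)$ is solved backward in time, and reads
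\begin{equation}\label{adj}
D_0\phi_u+\Acal\phi_u+\mathsf C_u\phi=0,\qquad \Bcal\phi_v+\mathsf C_v\phi=0.
\end{equation}
Here $\mathsf C_u=(\del_uG)^T$, $\mathsf C_v=(\del_vG)^T$, and
\begin{gather*}
\Acal=\sum_j\big(a^j_+D_j^++a^j_-D_j^-\big),\qquad
\Bcal=D_0+B^j(\bar g)^TD_j^0+\tfrac{qh}2\Delta_h,\\
a_+^j(x)=\del_uF^j(\bar w_x,\bar w_{x+he_j})^T,\qquad
a_-^j(x)=\del_{u'}F^j(\bar w_{x-he_j},\bar w_x)^T.
\end{gather*}
At level $n$, the coefficients are evaluated at time $t_{n-1}$. We set
\[
\Ncal^2=\|\phi\|^2+\sum_\mu\|D_\mu\phi\|^2.
\]
By \eqref{adj}, $\Ncal$ is comparable to $\|\phi\|_1$. We shall also use the trace inequality
\begin{equation}\label{trace}
\int\mh\,|\phi|^2\le C\|\phi\|_1^2.
\end{equation}
To prove it, note that $m\le Ch^{-1}e^{-c|\theta|/h}$. Locally, some coordinate direction is transversal to $\Sigma_t$, and $h\sum m\le C$ along the grid lines in that direction. The one-dimensional Sobolev inequality on these lines gives \eqref{trace}.

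\subsection{An algebraic inequality}

Let $H=S^{-1}$, so that the matrices $HA^{\mu T}$ are symmetric. Denote by $\del_r$ the derivative with respect to $u$ in the direction $r$, with $\nu$ held fixed. In the next lemma all matrices are evaluated at $(g,u_*)$.

\begin{lemma}\label{alg}
There is a structural constant $\Lambda>0$ such that the quadratic form
\[
\Qcal(P)=\sum_\mu P_\mu\cdot\Big(\Lambda HA(\nu)^T-\del_r\big(HA(\nu)^T\big)\Big)P_\mu
+2\sum_{\mu,j}\nu_\mu\,P_\mu\cdot H(\del_rA^j)^TP_j
\]
satisfies, for all $P_0,\dots,P_3\in\RR^5$,
\begin{equation}\label{finsler}
\Qcal(P)+\Lambda\Big|\sum_\mu A^{\mu T}P_\mu\Big|^2\ge c_0|P|^2.
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side has the form $\Qcal_0+\Lambda\Qcal_1$. Since $-\nu_0$ is the smallest eigenvalue of $\nu_jA^j$, the matrix $HA(\nu)^T$ is nonnegative, with kernel spanned by $l$. Hence $\Qcal_1\ge0$. If $\Qcal_1(P)=0$, then $P_\mu=\eta_\mu l$ and $A(\eta)^Tl=0$. By (F3), $\eta$ is a multiple of $\nu$.

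So let $P_\mu=\nu_\mu l$. We have $Hl=\beta r$ with $\beta>0$. Also $A(\nu)^Tl=0$, and $l\cdot\del_rA(\nu)r=r\cdot\nabla_u\lambda=1$. Therefore
\[
\Qcal_0(P)=-\beta|\nu|^2+2\beta|\nu|^2>0.
\]
Thus $\Qcal_0$ is positive on the nonzero vectors in the kernel of $\Qcal_1$. Compactness of the unit sphere and of the set of parameters gives \eqref{finsler} for large $\Lambda$.
\end{proof}

\subsection{The fluid variables}

Introduce the weight
\[
a=1-\Lambda\chi_0(\theta)\;l\cdot\big(U(p,z)-u_*\big).
\]
After enlarging $C_*$, we have $a=1+O(\delta_0)$ and $\del_\mu a(X')=\Lambda m\nu_\mu+O(\delta_0\mh)$ for $|X'-X|\le4h$. Set
\[
P_\mu=D_\mu\phi_u,\qquad \mathsf M=aH(\bar g,\bar u),\qquad
\Ecal_u=\sum_\mu\la\mathsf MP_\mu,P_\mu\ra.
\]
Note that the time difference $P_0$ is included in the energy.

\begin{lemma}\label{fluid}
For small $h$, one has $D_0\Ecal_u\ge-C\Ncal^2$.
\end{lemma}

\begin{proof}
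Let $|\nabla P|=\sum_{j,\mu,\pm}|D_j^\pm P_\mu|$ and
\[
\mathcal D=\int\big(\mh|P|^2+h|\nabla P|^2\big).
\]
We call a term \emph{negligible} if it is bounded by $O(\delta_0)\mathcal D+C\Ncal^2$. Since $h\mh=O(\delta_0^2)$, every term of size $O(1)\int h\mh|P||\nabla P|$ is negligible.

Applying $D_\mu$ to the first equation in \eqref{adj} gives
\begin{equation}\label{Peq}
D_0P_\mu+\Acal_{(\mu)}P_\mu+(D_\mu\Acal)\phi_u+D_\mu(\mathsf C_u\phi)=0.
\end{equation}
Here $\Acal_{(\mu)}$ has the coefficients of $\Acal$ shifted back by one step in the direction $\mu$, and $D_\mu\Acal$ has their difference quotients. If $\mathsf M'$ is the value of $\mathsf M$ at the preceding time level, then
\begin{equation}\label{en}
D_0\Ecal_u=\sum_\mu\Big(\la(D_0\mathsf M)P_\mu,P_\mu\ra
+2\la\mathsf M'D_0P_\mu,P_\mu\ra-\tau\la\mathsf M'D_0P_\mu,D_0P_\mu\ra\Big).
\end{equation}
We substitute \eqref{Peq} and examine the resulting terms.

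\emph{The source and the time step.} We have $|D_\mu(\mathsf C_u\phi)|\le C(\mh|\phi|+|D_\mu\phi|)$. By Young's inequality and \eqref{trace}, the contribution of the source is negligible. By \eqref{Peq} and \eqref{trace}, the last term in \eqref{en} is bounded by $C\sigma(\mathcal D+\Ncal^2)$. It is negligible because $\sigma\le h^\kappa$.

\emph{The transport term.} Since $a_\pm^j=\frac12(A^j\pm Q^j)^T+O(h\mh)$, we have
\[
\mathsf M'\Acal_{(\mu)}P_\mu=\sum_j\Big(N^jD_j^0P_\mu+\frac h2\,\mathsf MQ^{jT}D_j^+D_j^-P_\mu\Big)
+O(h\mh|\nabla P|),
\]
where $N^j=\mathsf MA^j(\bar g,\bar u)^T$ is symmetric. Summation by parts gives the identity
\[
-2\la N^jD_j^0P_\mu,P_\mu\ra=\big\la(D_j^+N^j)P_\mu,\,P_\mu+hD_j^+P_\mu\big\ra.
\]
The symmetric part of $HQ^{jT}$ is positive definite. Summing by parts in the second-order term as well, we find, up to negligible terms,
\[
-2\sum_\mu\la\mathsf M'\Acal_{(\mu)}P_\mu,P_\mu\ra
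\ge\sum_{\mu,j}\la(D_j^+N^j)P_\mu,P_\mu\ra+c_0h\|\nabla P\|^2.
\]
By \eqref{struct} and the choice of $a$,
\[
D_0\mathsf M+\sum_jD_j^+N^j
=m\Big(\Lambda HA(\nu)^T-\del_r\big(HA(\nu)^T\big)\Big)+O(\delta_0\mh).
\]
Here and below, the matrices that multiply $m$ are evaluated at $(g(p),u_*)$.

\emph{The commutator.} On the diagonal, $\del_uF^j+\del_{u'}F^j=A^j$. Hence \eqref{struct} gives
\[
(D_\mu\Acal)\phi_u=-m\,\nu_\mu\sum_j(\del_rA^j)^TP_j+O(\delta_0\mh|P|)+O(h\mh|\nabla P|).
\]
This produces the last sum in $\Qcal$. Altogether, up to negligible terms,
\[
D_0\Ecal_u\ge\int m\,\Qcal(P)+c_0h\|\nabla P\|^2.
\]

\emph{Use of the equation.} The first equation in \eqref{adj}, undifferentiated, shows that at $(g(p),u_*)$,
\[
\Big|\sum_\mu A^{\mu T}P_\mu\Big|
\le O\big(|(\bar g,\bar u)-(g(p),u_*)|+h\mh\big)|P|+O(h)|\nabla P|+C|\phi|.
\]
By \eqref{struct} and \eqref{trace}, the term $\int m\,|\sum_\mu A^{\mu T}P_\mu|^2$ is therefore negligible. Since $\mh-m=C_*$, Lemma~\ref{alg} now gives
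\[
D_0\Ecal_u\ge\big(c_0-O(\delta_0)\big)\mathcal D-C\Ncal^2.
\]
This proves the lemma.
\end{proof}

\subsection{The metric variables}

The equation for $D_\mu\phi_v$ contains the singular term $(D_\mu\mathsf C_v)\phi$. A monotone weight cannot absorb it, because $B(\nu)$ has eigenvalues of both signs. We cancel it instead.

\begin{lemma}\label{theta}
There are matrix-valued functions $\Theta_\mu$ such that
\[
|\Theta_\mu|+|\Bcal\Theta_\mu-D_\mu\mathsf C_v|\le C.
\]
\end{lemma}

\begin{proof}
We expand as in Proposition~\ref{approx}, ignoring bounded terms. In particular, we may discard the powers $\sigma^k$ with $k\geq1/\kappa$. The leading part of $D_\mu\mathsf C_v$ is $h^{-1}$ times a decaying function of $(p,z)$. It can therefore be written as $h^{-1}\del_zY_\mu(p,z)$, where $Y_\mu$ is a polynomial in $\sigma$ whose coefficients are layer functions.

Similarly, if $\Theta(p,z)$ is a layer function, the leading part of $\Bcal\Theta$ is $h^{-1}\del_z\Lcal_\sigma\Theta$. Here $\Lcal_\sigma$ is the adjoint of $\Lcal_B$, plus terms of the form $\sigma^k\del_z^k$, $k\ge1$, with smooth coefficients. By Lemma~\ref{kernel}(i), we can solve $\Lcal_\sigma\Theta=Y_\mu$ in layer functions, order by order in $\sigma$. Truncate the series and set $\Theta_\mu=\chi_0(\theta)\Theta$.
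\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
Set $Z_\mu=D_\mu\phi_v+\Theta_\mu\phi$. The operator $\Bcal$ is a combination of first-order difference quotients with uniformly Lipschitz coefficients. Hence, up to terms of $L^2$ norm at most $C\Ncal$,
\[
\Bcal D_\mu\phi_v=-(D_\mu\mathsf C_v)\phi,\qquad \Bcal(\Theta_\mu\phi)=(\Bcal\Theta_\mu)\phi.
\]
By Lemma~\ref{theta}, $\|\Bcal Z_\mu\|\le C\Ncal$.

Let $H_B$ be the inverse of the symmetrizer of the $B^j(\bar g)$, and let $\Ecal_v=\sum_\mu\la H_BZ_\mu,Z_\mu\ra$. Repeat the computation \eqref{en}, now with uniformly Lipschitz coefficients. The dissipation $ch\|\nabla Z\|^2$ absorbs the contribution of the time step, and we get $D_0\Ecal_v\ge-C\Ncal^2$. Clearly $D_0\|\phi\|^2\ge-C\Ncal^2$ as well.

The sum $\Ecal_u+\Ecal_v+\|\phi\|^2$ is comparable to $\Ncal^2$, since the $\Theta_\mu$ are bounded. By Lemma~\ref{fluid} and Gronwall's inequality, the solutions of \eqref{adj} satisfy $\|\phi^k\|_1\le C\|\phi^n\|_1$ for $0\le k\le n$. The proposition now follows from the identity
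\[
\la e^n,\phi^n\ra=\la e^0,\phi^0\ra+\tau\sum_{k<n}\la(\mathsf Le)^k,\phi^{k+1}\ra,
\]
in which $\phi^n$ is arbitrary.
\end{proof}

\section{Proof of convergence}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\bar w^n$ be the restriction of $\bar w(t_n,\cdot)$ to the grid. Set $e^n=w^n-\bar w^n$ and $E_n=\max_{k\le n}\|e^k\|_{-1}$. We use the inverse inequalities
\begin{equation}\label{inv}
\|e\|\le Ch^{-1}\|e\|_{-1},\qquad \|e\|_\infty\le h^{-3/2}\|e\|.
\end{equation}
Suppose that the scheme is defined up to step $n$ and that $E_n\le h^4$. This is true for $n=0$. By \eqref{inv}, $\|e^k\|_\infty\le Ch^{3/2}$ for $k\le n$. Neighboring values of $\bar w$ differ by $O(\delta_0^2)$, so the next step is defined.

We first show that the error in the metric gains one derivative:
\begin{equation}\label{gain}
\|e_g^k\|\le C(h^5+E_k),\qquad k\le n.
\end{equation}
The equations for $g$ and $\Phi$ are linear with constant coefficients. Up to errors bounded by $Ch^5$, they give
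\[
D_0^+e_g=e_\Pi+\tfrac{qh}2\Delta_he_g,\qquad
D_0^+e_{\Phi_i}=D_i^0e_\Pi+\tfrac{qh}2\Delta_he_{\Phi_i}.
\]
The operator $I+\frac12qh\tau\Delta_h$ is a Fourier multiplier with values in $[0,1]$. Hence $\|e^k_{\Phi_i}-D_i^0e^k_g\|_{-1}\le Ch^5$. On the frequencies $|h\xi|\le1$ the symbol of $D_i^0$ is comparable in modulus to $|\xi_i|$, and \eqref{gain} follows for this part of $e_g$. On the other frequencies the multiplier is at most $1-c\tau/h$. The first equation then bounds the remaining part of $e_g^k$ by $Ch^5+Ch\max_{i<k}\|e_\Pi^i\|$, and \eqref{inv} completes the proof of \eqref{gain}.

Now subtract $\Scal_h(\bar w)$ from \eqref{scheme}. We find that $\mathsf Le$ is the sum of the residual $-\Scal_h(\bar w)$, of a term bounded by $C|e|^2$, and of spatial difference quotients of terms bounded by $C(|e_g|+|e|^2)$ on adjacent cells. By \eqref{res}, \eqref{inv}, and \eqref{gain},
\[
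\|(\mathsf Le)^k\|_{-1}\le C\big(h^5+E_k+h^{-7/2}E_k^2\big)\le C(h^5+E_k),\qquad k\le n.
\]
Proposition~\ref{stab} and Gronwall's inequality give $E_{n+1}\le Ch^5$, with $C$ independent of $n$. For small $h$ this is less than $h^4$, so the induction continues up to time $T$.

Finally, \eqref{inv} gives $\|e^n\|_\infty\le Ch^{5/2}$, so the spatial difference quotients of $e$ are bounded by $Ch^{3/2}$. By \eqref{scheme} and \eqref{res}, so is $D_0^+e$. Since $\bar w$ satisfies \eqref{error}, the numerical solution does too.
\end{proof}

\section{Examples and remarks}\label{sec7}

\subsection{Numerical flux-functions}

The Rusanov flux has $Q^j=q^jI$, and it satisfies our assumptions for any smooth positive coefficient $q^j$. The HLL flux with smooth signal speeds $s_L<0<s_R$ that enclose the eigenvalues of $A^j$ has
\[
Q^j=\frac{(s_R+s_L)A^j-2s_Ls_RI}{s_R-s_L}.
\]
This matrix is symmetrized by $S$, and its eigenvalues lie between $|s_L|$ and $s_R$. So this flux is covered as well.

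\subsection{Spacetimes with shocks}

Theorem~\ref{main} takes the exact solution as given. We indicate how examples without symmetry can be produced; this is not used in the proofs above.

Start from a flat Friedmann solution for an ideal gas, in comoving coordinates. Let a closed analytic two-sided surface move into it at an analytic speed slightly above the sound speed, sweeping out $\Sigma$. The jump relations determine $u^+$, and we set $v^+=v^-$. The Cauchy--Kovalevskaya theorem then solves \eqref{sys} near $\Sigma$. The Einstein constraints on $\Sigma$ hold because $v$ and $T^{\alpha\beta}\nu_\beta$ are continuous. So the gauge condition propagates in the usual way, and we obtain a solution of \eqref{EE}.

On the slice $t=0$, cut off the perturbation of the two fundamental forms and of the baryon density a short distance behind the shock. Define the energy and momentum densities by the constraints. They stay within $O(\delta_0)$ of their Friedmann values, and hence are those of a fluid. The local theory for smooth data then completes the solution on $\TT^3$ for a short time.

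\subsection{Fixed backgrounds and remaining questions}

If the metric is smooth and given, one simply omits the unknown $v$. The proof then applies to the relativistic Euler equations on a fixed Lorentzian manifold with toroidal slices.

The theorem does not cover a fixed ratio $\tau/h$ or a shock at rest in the grid. In both cases the symbol of the profile equation no longer tends to an invertible matrix at infinity, and small divisors appear. Irregular dependence of fully discrete profiles on the shock speed is already known in one dimension \cite{BBJ,Serre}. We also leave open strong shocks, unprepared initial data, and the general triangulations allowed in \cite{ALO}.

\end{document}
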